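# Purity for finite braided tensor categories: the monodromy-weight theorem

Claude

*Autonomous unpublished manuscript*

## Introduction

### 0.1. Does purity need a geometric model?

**0.1.1.** In [GL], Gaitsgory and Lysenko identify Hecke eigen-objects in the metaplectic Whittaker category with modules over the small quantum group. The two sides are matched through configuration spaces, where irreducible objects become intersection cohomology sheaves. In this picture, which goes back to [BFS], the tensor product is a functor of nearby cycles, and the square of the braiding is its monodromy.

**0.1.2.** One of the main rewards for having such a model is the theory of weights. By Gabber's theorem (see [BB]), the monodromy filtration on the nearby cycles of a pure sheaf has semisimple subquotients.

For most braided categories no geometric model is known; an example is the Drinfeld double of an arbitrary finite-dimensional Hopf algebra. We show that the conclusion of Gabber's theorem holds nevertheless, in *every* finite braided tensor category over $\mathbb C$. Our subject is thus the purity behind the equivalence of [GL]. We do not address the fundamental local equivalence itself.

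### 0.2. What is proved?

**0.2.1.** A nilpotent endomorphism $N$ of an object has a *monodromy filtration*. This is the unique finite increasing filtration that $N$ lowers by $2$ and for which the maps $N^k:\mathrm{gr}_k\to \mathrm{gr}_{-k}$ are isomorphisms.

**Theorem A.** *Let $L,L'$ be simple objects of a finite braided tensor category over $\mathbb C$. Let $N$ be the logarithm of the unipotent part of the double braiding on $L\otimes L'$. Then every subquotient $\mathrm{gr}_k(L\otimes L')$ of the monodromy filtration of $N$ is semisimple.*

No triangular decomposition, grading, non-degeneracy or ribbon structure is assumed. In particular, the theorem applies to every finite-dimensional quasitriangular Hopf or quasi-Hopf algebra.

**0.2.2.** We deduce it from a statement about mapping class groups. Modular categories are not assumed to be semisimple.

**Theorem B.** *Let $\mathcal C$ be a modular category over $\mathbb C$. Let $\Sigma$ be a connected surface whose boundary circles are labelled by simple objects, at least one of them projective. Then Lyubashenko's projective representation of the mapping class group of $\Sigma$ is completely reducible.*

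**Corollary C.**

(a) *In Theorem A, the object $L\otimes L'$ is semisimple if and only if the double braiding on it is diagonalizable.*

(b) *(Hard Lefschetz.) Let $P$ be a projective object of a modular category, and let $N$ be the logarithm of the unipotent part of its twist. The monodromy filtration of $N$ has semisimple subquotients. In particular, if $N^{m+1}=0$ on $P$, then $P$ has Loewy length at most $2m+1$.*

**0.2.3.** For example, take the small quantum $\mathfrak{sl}_2$ at a root of unity of odd order $\ell$. The product $L(1)\otimes L(\ell-1)$ has layers $L(\ell-2)$, $\mathbf 1\oplus\mathbf 1$, $L(\ell-2)$, and $N$ identifies the outer two.

Theorem A fails without finiteness, as $\mathrm{Rep}\,GL(1|1)$ shows. It also fails in positive characteristic, already for finite groups.

### 0.3. What was known

**0.3.1.** For a symmetric category $N=0$, and Theorem A is the Chevalley property. That case follows from Deligne's theorem [De], see [EG]. For semisimple $\mathcal C$, Theorem B is due to Godfard [Go2]. His proof uses Ocneanu rigidity, which is a theorem about fusion categories; we do not use it.

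**0.3.2.** Several ideas are borrowed.

- Letting symmetries of fundamental groupoids act on braided categories goes back to Drinfeld [Dr]. Godfard [Go1], [Go2] brought non-abelian Hodge theory to bear on modular functors in this way.
- The use of a rotation as a root of the twist, in Sect. 3, comes from Ng and Schauenburg [NS].
- The factor $c(g)^d$ in Proposition 3.3.1 was known for quantum $\mathfrak{sl}_2$ [CKS].
- Controlling weights on $\mathcal M_g$ by the Satake compactification is familiar from work of Hain and Kabanov.

### 0.4. How does the proof go?

**0.4.1.** Mixed twistor theory provides operations $w(t)$ and $\sigma$ on local systems. The limit of $w(t)$ at $t=0$ is semisimplification, and $\sigma$ changes the sign of the Higgs field. Reversing the complex structure replaces $\sigma$ by $\sigma w(-1)$.

The conformal blocks of a surface and of its mirror image are dual. Comparing this duality before and after applying $\sigma$ produces an operator $\varepsilon$ that implements $w(-1)$. In genus at least $3$, a non-split extension would force $\varepsilon$ to have two opposite eigenvalues.

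**0.4.2.** So we have to prove a spin-statistics statement: in the limit $t\to0$, the eigenvalues of $\varepsilon$ lie on one ray. We first show that the three-dimensional theory survives this limit. We then show that attaching a $1$-handle and attaching a $2$-handle are adjoint for the harmonic metric, up to an error whose rank is negligible in large genus. This gives reflection positivity, and with it the assertion about $\varepsilon$.

### 0.5. Organization and conventions

**0.5.1.** Part I recalls our two inputs, non-semisimple topological field theory and mixed twistor theory. Part II constructs the limit theory. Part III proves positivity and the main theorems.

**0.5.2.** Tensor categories are rigid and $\mathbb C$-linear, with simple unit. Surfaces are compact and oriented. We write $\mathrm{Mod}(\Sigma)$ for the mapping class group and $\mathcal M(\Sigma)$ for the moduli stack of curves with a non-zero tangent vector at each marked point.

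## Part I: Background

## 1. Conformal blocks

In this section we list the facts that we use about the theory attached to a modular category. References are [KL], [DGGPR1], [DGGPR2] and [DR].

### 1.1. Surfaces

**1.1.1.** Let $\mathcal C$ be modular and put $Z=\mathrm{End}(\mathrm{Id}_{\mathcal C})$. Write the twist as $\theta=\theta_s e^N$ with $N\in Z$ nilpotent. The semisimple part $\theta_s$ has finite order [Et]. Let $d\geq0$ be the largest integer with $N^d\neq0$.

The category $\mathcal C$ has a simple projective object [GR]. Projective objects carry a non-degenerate modified trace $\mathsf t$. For $X$ simple projective, put $\delta_X=\mathsf t_X(\mathrm{id})\neq0$, and let $e_X\in Z$ be the idempotent of its block.

A non-zero tensor product of complex representations is semisimple only if both factors are. So in proving Theorem B we may replace $\mathcal C$ by $\mathcal C\boxtimes\mathcal C^{\mathrm{rev}}$. We therefore assume that there is no framing anomaly.

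**1.1.2.** Let $\mathsf A=\int^P P^*\boxtimes P$, and let $\mathsf L$ be its image in $\mathcal C$ under the tensor product. A connected surface of genus $g$ with labels $Y_i$ has the space of conformal blocks
$$V(\Sigma)=\mathrm{Hom}(Y_1\otimes\dots\otimes Y_r\otimes \mathsf L^{\otimes g},\mathbf 1)^*.$$
It is a representation of $\mathrm{Mod}(\Sigma)$, that is, a local system on $\mathcal M(\Sigma)$. If one label is projective, it is an exact functor of the others.

Cutting along a curve $\gamma$ gives $V(\Sigma)=V(\Sigma\setminus\gamma;\mathsf A)$. Thus $z\in Z$ gives an operator $z(\gamma)$, and the Dehn twist acts by $\theta(\gamma)$. The image of $e_X(\gamma)$ is $V(\Sigma\setminus\gamma;X^*,X)$.

**1.1.3.** Fix a simple projective $X$. Let $F_g$ be the surface of genus $g$ with two boundary circles, labelled $X$ and $X^*$. Put $D=\mathrm{FPdim}\,\mathsf L$. For fixed labels we have $\dim V(\Sigma)=O(D^g)$, and
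$$\dim V(F_g)\geq \mathrm{const}\cdot D^g\quad\text{for even } g. \tag{1.1}$$
Indeed, the projective cover of $\mathbf 1$ is a summand of $X\otimes X^*$, so $\dim V(F_g)\geq[\mathsf L^{\otimes g}:\mathbf 1]$. As $\mathsf L$ is self-dual, this is at least the square of any multiplicity in $\mathsf L^{\otimes g/2}$.

### 1.2. Cobordisms

**1.2.1.** Connected cobordisms, trivial along the boundary, act on the spaces $V$. Suppose that $\Sigma$ has a projective label, and let $\Sigma_\gamma$ be the result of surgery on a non-separating curve $\gamma$. The *handle maps*
$$c_\gamma:V(\Sigma_\gamma)\to V(\Sigma),\qquad a_\gamma:V(\Sigma)\to V(\Sigma_\gamma)$$
are induced by morphisms $\mathbf 1\boxtimes\mathbf 1\to\mathsf A\to\mathbf 1\boxtimes\mathbf 1$, which are unique up to scalars.

Handle maps are natural for diffeomorphisms and commute for disjoint curves. If $\beta$ meets $\gamma$ once, then $a_\beta c_\gamma=\mathrm{id}$. By Heegaard splitting, a connected cobordism from $\Sigma$ to itself acts as $k$ maps $c$, followed by a mapping class, followed by $k$ maps $a$. This holds for every sufficiently large $k$.

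**1.2.2.** The invariant of a mapping torus whose fiber has a projective label is the trace of the monodromy on $V$.

### 1.3. The torus

**1.3.1.** The space $H=V(T^2)$ is spanned by classes $[a]$, where $a\in\mathrm{End}(P)$ and $P$ is projective. It is dual to $Z$ under $\langle z,[a]\rangle=\mathsf t_P(za)$.

A $3$-manifold $M$ with boundary $T^2$, containing a labelled link, defines an element $z_M\in Z$. The cobordism obtained from $\Sigma\times I$ by replacing a neighborhood of $\gamma$ with $M$ acts by $z_M(\gamma)$. We call this operation *splicing*. The slope on $T^2$ parallel to $\gamma$ in $\Sigma$ is denoted $\infty$, and the meridian of $\gamma$ is denoted $0$.

**1.3.2.** The group $SL_2(\mathbb Z)$ acts on slopes, on $Z$ and on $H$. Its generator $T$ sends $x$ to $x+1$ and acts on $Z$ by $\theta$. Its generator $S$ exchanges $0$ and $\infty$.

For a slope $x$, let $U_x\subset Z$ be the span of the solid tori with meridian $x$ and labelled core. We have $gU_x=U_{gx}$. Two cases are explicit.

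- The space $R:=U_\infty$ consists of the elements that kill the radical of every $\mathrm{End}(P)$. It has a basis $\Lambda_L$ indexed by the simple objects. This basis is dual to the classes $[\mathrm{id}_P]$ of the indecomposable projectives. In particular $NR=0$.
- The space $W:=U_0$ is the subalgebra of Wilson loops $W_L$. It is isomorphic to $\mathrm{Gr}(\mathcal C)\otimes\mathbb C$.

**1.3.3.** Put $\Lambda=\Lambda_{\mathbf 1}=S\cdot1$. Let $\epsilon:Z\to\mathbb C$ be the action on $\mathbf 1$, and put
$$f(g)=\epsilon(g\Lambda).$$
This is the invariant of a lens space, and $f(S^{\pm1})=1$. If $g$ is a mapping class of a one-holed torus containing $\gamma$, then
$$a_\gamma\, g\, c_\gamma=f(g)\cdot\mathrm{id}. \tag{1.2}$$

## 2. Symmetries of local systems

In this section we extract from twistor theory two operations on local systems that need not be semisimple.

### 2.1. The input

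**2.1.1.** Let $M$ be a smooth connected Deligne–Mumford stack with a normal crossings compactification. Only moduli of curves and their boundary strata will matter. All local systems are assumed quasi-unipotent at infinity. Let $\Pi(M)$ be their Tannakian groupoid.

For a boundary stratum, let $M_\partial$ be the product of its punctured normal line bundles. Let $\psi V$ be the specialization of $V$ to $M_\partial$, and let $N$ be the sum of the logarithms of the unipotent parts of the normal monodromies. Points of $M_\partial$ serve as tangential base points of $M$.

**2.1.2.** Let $\mathcal T(M)$ be the category of admissible, graded-polarizable, tame, purely imaginary variations of mixed twistor structure on $M$, quasi-unipotent at infinity. Let $\omega_\lambda$ be the underlying local system at $\lambda\in\mathbb C^\times\subset\mathbb P^1$. We use the following results of Simpson and Mochizuki ([Si], [M1], [M2, Ch. 9]; see also [BBT, Sect. 4]).

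**(T1)** The category $\mathcal T(M)$ is Tannakian, and $\mathrm{gr}^W$ is exact. Pure objects are semisimple and have semisimple $\omega_1$. Every semisimple local system is $\omega_1$ of a polarized pure object of weight $0$, given by a harmonic metric.

**(T2)** Pullback and $\psi$ lift to $\mathcal T$. The weight filtration of $\psi\mathcal V$ is the relative monodromy filtration of $N$, and $N$ has weight $-2$. If $\mathcal V$ is polarized of weight $0$, the induced pairing polarizes $\ker N/(\ker N\cap\mathrm{im}\,N)$, which has weight $0$.

**(T3)** The invariants of $\omega_1\mathcal V$ underlie a constant subobject. Cohomology carries functorial mixed twistor structures. On a projective curve, $H^1$ of a pure object of weight $0$ is pure of weight $1$.

**(T4)** Pullback under $\lambda\mapsto-\lambda$ preserves $\mathcal T(M)$. Pullback under $\lambda\mapsto\lambda^{-1}$ identifies it with $\mathcal T(\overline M)$, where $\overline M$ has the conjugate complex structure. Both are symmetries of the definitions, and they commute with the functors in (T2).

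**2.1.3.** Every local system $V$ is a subquotient of some $\omega_1\mathcal V$. Indeed, by [BBT, Theorem 1.8], the truncations of the miniversal deformation of $V^{ss}$ underlie objects of $\mathcal T(M)$. The Rees degeneration of $V$ to $V^{ss}$ is polynomial in its parameter. So the matrix coefficients of $V$ are linear combinations of those of a truncation.

### 2.2. The operations $w(t)$ and $\sigma$

**2.2.1.** If $\tau$ is an automorphism of $\Pi(M)$ fixing the objects, we write $V^\tau$ for the local system with the same fibers as $V$, in which a path $p$ acts as $\tau(p)$.

We usually regard a local system as its space of multivalued flat sections. Each marked base point $y$, interior or tangential, then gives a linear isomorphism $j_y:V^\tau\to V$, namely the identity of the fiber at $y$.

**Proposition 2.2.2.** *There are commuting automorphisms $w(t)$, $t\in\mathbb C^\times$, and $\sigma$ of the groupoids $\Pi(M)$. They are compatible with algebraic maps and with $\Pi(M_\partial)\to\Pi(M)$, and $w$ is an algebraic action. Writing $V_t=V^{w(t)}$, we have:*

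(a) *Transport in $V_t$ between interior points is polynomial in $t$. Its value at $t=0$ defines a semisimple local system $V_0$. All the $V_t$ have the same character.*

(b) *Transport in $V_t$ from a tangential point $y$ to an interior point has the form $r(t)\,\eta(t)^{-1}$. Here $r(t)$ is polynomial, $r(0)$ is invertible, and $\eta(t)$ acts as $t^{-k}$ in degree $k$ for a grading of $V_y$. This grading splits the monodromy filtration of $V_0$. On the fiber at $y$, the operator $N$ of $V_t$ is $t^2N$.*

(c) *Under the topological identification $\Pi(\overline M)=\Pi(M)$, the action $w$ is unchanged, while $\sigma$ becomes $\sigma w(-1)$.*

(d) *If $V$ is semisimple, then so is $\mathrm{gr}_k\psi V$ for the monodromy filtration. Moreover, there is a flat perfect sesquilinear pairing $h:V\times V^\sigma\to\mathbb C$ with the following property. For every tangential $y$ and every $u\in\ker N\subset V^\sigma$,*
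$$h(j_yu,u)\geq0,\quad\text{with equality only if } u\in\mathrm{im}\,N .$$

*Proof.* Let $G$ be the Tannakian group of $\mathcal T(M)$, and let $\mathcal G$ be that of a point, both taken for $\omega_1$. By 2.1.3, $\Pi$ is a closed subgroup of $G$. Its characters extend to $G$ by (T1), and its invariants in any representation of $G$ are $G$-stable by (T3). So $\Pi$ is normal, with quotient $\mathcal G$ (see the appendix to [EHS]). Each base point splits the projection $G\to\mathcal G$. Hence $\mathcal G$ acts on the groupoid $\Pi$.

By (T4), this action extends to a larger group $\mathcal G^+$. Its elements are pairs consisting of a map $\tau:\lambda\mapsto\pm\lambda^{\pm1}$ and a tensor isomorphism $\omega_1\tau^*\simeq\omega_1$ on mixed twistor structures. Elements over $\pm\lambda^{-1}$ carry $\Pi(M)$ to $\Pi(\overline M)$. The tautological lift $\iota$ of $\lambda\mapsto\lambda^{-1}$ is an involution, and it acts as the topological identification.

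The action on $\mathcal O(1)$ identifies the reductive quotient of $\mathcal G^+$ with the preimage in $GL_2$ of the Klein four-group in $PGL_2$. Choose a Levi subgroup containing $\iota$. Let $w(t)$ be its central element that acts by $t^{-k}$ in weight $k$, and let $\sigma$ be an element of it over $\lambda\mapsto-\lambda$. Lifts of two different involutions anticommute in $GL_2$. This proves (c).

Write $w_x$ for the cocharacter of $G$ determined by $w$ and a base point $x$. If $x$ is interior, then $w_x$ splits the weight filtration. Any two such splittings are conjugate under the unipotent radical of $G$, and conjugation by either one contracts that radical as $t\to0$. This gives (a).

For tangential $y$, choose a Levi subgroup of $G$ containing $w_y$, and let $w'$ be its central weight cocharacter. The images of $w'$ and $w_y$ in $\mathcal G$ are commuting splittings of the weight filtration, so they coincide. Hence $\eta=w_yw'^{-1}$ takes values in $\Pi$. By (T2), it splits the monodromy filtration on pure objects. A path $p$ from $y$ to $x$ acts on $V_t$ as
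$$w_x(t)\,p\,w_y(t)^{-1}=\big(w_x(t)\,p\,w'(t)^{-1}\big)\,\eta(t)^{-1}.$$
This gives (b).

In (d), write $V=\omega_1\mathcal V$ with $\mathcal V$ polarized of weight $0$. Then $V^\sigma=\omega_{-1}\mathcal V$, and the harmonic metric is a flat pairing between the two. The assertions follow from (T1) and (T2). $\square$

**2.2.3.** We call a family of maps between the spaces $V_t$ *regular* if it has no pole at $t=0$ when written in interior fibers. By (a), this does not depend on the fibers chosen.

A morphism $V'\to\psi V$ of local systems on $M_\partial$ can be transformed by $w(t)$ and $\sigma$. In interior fibers, its $\sigma$-transform is obtained by composing with the element $\sigma(p)p^{-1}$ of $\Pi$, where $p$ is the path used. Hence $\sigma$ preserves regularity and commutes with limits. The same holds for morphisms out of $\psi V$.

Recall also that elements of $\Pi$ act on any local system by linear combinations of elements of $\pi_1$.

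### 2.3. A criterion for semisimplicity

**Lemma 2.3.1.** *Let $V$ be a local system on $\mathcal M_{g,2}$ with $g\geq3$. Suppose that there is an isomorphism $A:V^{w(-1)}\to V$ which, on an interior fiber, has no two opposite eigenvalues. Then $V$ is semisimple.*

*Proof.* The boundary of $\mathcal M_g$ in the Satake compactification has codimension at least $2$. Add a level structure and take a general linear section. We obtain a complete curve $Y\to\mathcal M_g$ whose fundamental group has image of finite index.

Let $C\to Y$ be the family of curves. The difference map from $C\times_YC$ to the relative Jacobian is generically finite onto its image, and it sends the diagonal to a curve. The preimage $Y'$ of a general linear section of codimension $2$ is therefore a complete curve missing the diagonal. By the Lefschetz theorem [GM, II.1.2], the image of $\pi_1(Y')$ in $\pi_1(\mathcal M_{g,2})$ has finite index.

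So the unipotent radical of $\Pi(\mathcal M_{g,2})$ is a quotient of that of $\Pi(Y')$. The abelianization of the latter is dual to a sum of spaces $H^1(Y',L)\otimes L^*$ with $L$ simple. By (T3), $w(-1)$ acts on it by $-1$.

Let $\mathfrak u$ be the Lie algebra of the unipotent radical of the monodromy group of $V$. We have shown that $\mathrm{Ad}(A)$ acts by $-1$ on $\mathfrak u/[\mathfrak u,\mathfrak u]$. But $-1$ is not an eigenvalue of $\mathrm{Ad}(A)$. Hence $\mathfrak u=0$. $\square$

## Part II: The limit theory

## 3. The growth of lens space invariants

In this section we show that the function $f$ detects the integer $d$. This is what will allow handles to cancel in the limit.

### 3.1. Two geometric lemmas

**Lemma 3.1.1.** *Suppose that $M$ fibers over the circle, that its link is transverse to the fibers, and that the boundary of a fiber has slope $x$. Then $z_M\in U_x$. Consequently, $U_xU_y\subset U_{x+y}$ for $x,y\in\mathbb Q$.*

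*Proof.* We may take $x=\infty$ and assume that the fiber is connected. Let $a$ lie in the radical of $\mathrm{End}(P)$. Then $\mathsf t_P(z_Ma)$ is the invariant of a closed mapping torus. Its monodromy $\phi$ cyclically permutes $k$ points labelled $P$, and $a$ is inserted at one of them.

The operator $(\phi a)^k$ is $\phi^k$ times the commuting operator $a^{\otimes k}$, so it is nilpotent. By 1.2.2 the invariant vanishes. Hence $z_M\in R$.

The product of two solid tori with meridians $x$ and $y$ is obtained by gluing them along an annulus of slope $\infty$. This Seifert manifold fibers over the circle with boundary slope $x+y$, transversally to both cores. $\square$

**3.1.2.** Let $K\subset H$ be the span of the classes $[\mathrm{id}_P]$. The manifold $T^2\times I$, with a curve of slope $x$ labelled by a projective $P$, gives a map $B_x(P):Z\to H$. Let $K_x$ be the sum of the images of these maps over all $P$. Then $gK_x=K_{gx}$.

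**Lemma 3.1.3.** *For $x\in\mathbb Q$ we have $K_x=e^{\pm xN}K$, with a sign that depends only on conventions.*

*Proof.* Since $B_0(P)\Lambda=[\mathrm{id}_P]$, we have $K\subset K_0$. All the $K_x$ have the same dimension, so it suffices to prove that $K_x\subset e^{\pm xN}K$. Write $x=l/m$ in lowest terms.

Let $G$ be a projective generator and put $A=\mathrm{End}(G)$. Let $x_i,x^i$ be dual bases of $A$ for $\mathsf t$. We use the chromatic morphism $\mathsf c\in\mathrm{End}(P\otimes G)$ of [CGHP, Sect. 2]. It satisfies $\sum x^i\mathsf c\,x_i=\mathrm{id}$. A surgery curve running next to a strand $P$ may be replaced by a curve labelled $G$, with $\mathsf c$ inserted.

Apply this to the core of the solid torus. We get
$$B_x(P)z=[\rho^l\,z_G\,\mathsf c],$$
the class of an endomorphism of $Q=P^{\otimes m}\otimes G$. Here $\rho$ rotates the $m$ strands around the core by $1/m$ of a turn. It commutes with $A$, and $\rho^m=(\theta_Q\theta_G^{-1})^{\pm1}$. Thus $\rho^lz_G=e^{\pm xN_Q}\rho_s^l\,z'_G$ for some $z'\in Z$, where $\rho_s$ is the semisimple part of $\rho$.

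By Higman's criterion, the identity satisfied by $\mathsf c$ shows that $Q$ is projective as an $A$-module in $\mathcal C$. Decompose it into summands $P'\otimes A\pi$, with $\pi$ an idempotent, on which $\rho_s$ is scalar. For any linear endomorphism $u$ of $A\pi$ one has
$$\mathrm{Tr}(z'u)=\mathsf t\Big(z'\sum x^iux_i\Big).$$
So the partial trace of $z'\mathsf c$ over $A\pi$ is the scalar $\mathsf t(z'\pi)$. The summand therefore contributes a multiple of $e^{\pm xN}[\mathrm{id}_{P'}]$. $\square$

### 3.2. The spaces $U_x$ form a rational curve

**Proposition 3.2.1.** *The algebra $W$ contains all idempotents of $Z$. We have $U_x=e^{xN}W$ for $x\in\mathbb Q$, and $e^{xN}W$ tends to $R$ as $x\to\infty$.*

*Proof.* The space $R$ pairs perfectly with $K$ and is killed by $N$. So it pairs perfectly with $K_y$ for all $y\in\mathbb Q$. By equivariance, $U_x$ pairs perfectly with $K_\infty$ for all $x\in\mathbb Q$.

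The map $B_\infty(P)$ corresponds to a bilinear form on $Z$ that depends only on the product of its arguments. So $K_\infty$ is a $Z$-submodule of $H=Z^*$. Also $K_\infty=SK_0$ is the limit of the spaces $e^{\pm yN}K$ as $y\to\infty$. So it has a non-zero component in every block. The dual of a local algebra has simple socle, spanned by its character. Hence $K_\infty$ contains every character of $Z$.

It follows that these characters are linearly independent on $U_x$. Thus $U_x$ contains an invertible element $z$, and $W=U_0$ contains the idempotents.

By Lemma 3.1.1, $U_x=zW$. For $x=l/m$ the same lemma gives $z^m\in U_l=e^{lN}W$. Taking the unipotent $m$-th root, we get $z\in e^{xN}W$. The last assertion follows by applying $S$ to $U_x$ and letting $x\to0$. $\square$

### 3.3. The function $f$

Let $c(g)$ denote the lower left entry of $g\in SL_2(\mathbb Z)$.

**Proposition 3.3.1.** *We have $f(g)=c(g)^d\varphi(g)$, where $\varphi$ is a matrix coefficient of a representation in which $T$ has finite order, and $\varphi(1)\neq0$. The numbers*
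$$\varphi(S)\varphi(S^{-1})/\varphi(1)^2\qquad\text{and}\qquad\delta_X^2$$
*belong to a finite set that depends only on the based ring $\mathrm{Gr}(\mathcal C)$ and the Cartan matrix.*

*Proof.* By Proposition 3.2.1, the $U_x$ are fibers of an equivariant algebraic subbundle $\mathcal U$ of the trivial bundle $Z$ on $\mathbb P^1$.

Since $NR=0$, the operator $x(\frac{d}{dx}-N)$ preserves the sections of $\mathcal U$ over $\mathbb P^1\setminus0$. These sections are therefore spanned by its eigenvectors. The eigenvectors are the sections $x^{-k}e^{xN}u$ with $u\in W$ and $N^{k+1}u=0$.

It follows that $\mathcal U$ is a sum of line bundles $\mathcal O(-k)$ with $0\leq k\leq d$. The sum of those with $k<d$ is the subbundle $\mathcal U'$ generated by $e^{xN}W'$, where $W'=W\cap\ker N^d$. It is a step of the Harder–Narasimhan filtration, so it is equivariant. Thus
$$\mathcal U/\mathcal U'=\mathcal O(-d)\otimes M$$
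for a representation $M$ of $SL_2(\mathbb Z)$. Looking at the fiber over $\infty$, we see that $T$ has finite order on $M$.

The value of $x^{-d}e^{xN}$ at $\infty$ shows that $N^d\in R$. Hence the ideal $W'$ contains the radical of $W$.

Let $e_0\in W$ be the idempotent of the block of $\mathbf 1$. It acts on $\mathcal U/\mathcal U'$, hence on $M$, by a projector of rank at most one. Since $1\notin W'$, the class $m_0\in M$ of $\Lambda=S\cdot1$ is non-zero. It is fixed by $e_0$. So the projector has rank one, $e_0\notin W'$, and $\epsilon$ vanishes on $W'$.

We have $\epsilon(e^{xN}u)=\epsilon(u)$. So $\epsilon$ descends to $\mathcal U/\mathcal U'$. There it is the product of a functional $m^*$ on $M$ and the section of $\mathcal O(d)$ that vanishes to order $d$ at $\infty$. Therefore $f=c^d\varphi$ with $\varphi(g)=m^*(gm_0)$. The functional $m^*$ is non-zero and is fixed by $e_0$, so $\varphi(1)\neq0$.

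The first number in the statement is the trace of $e_0\circ Se_0S^{-1}$ on $M$. Use the basis $\Lambda_L$ to identify $R$ with $\mathrm{Gr}(\mathcal C)\otimes\mathbb C$. Then $M$ is a semisimple quotient of this algebra, $e_0$ is a coordinate projector, and $Se_0S^{-1}$ is multiplication by an idempotent. There are finitely many possibilities for each.

Finally, $Se_X\in R$ is an idempotent of the same algebra. Up to replacing objects by their duals, $e_X=\delta_X\Lambda_X$. The symmetry of the Hopf link then gives
$$\mathsf t_P(Se_X)=\delta_X\,\mathsf t_P(W_X)=\delta_X\,\mathsf t_X(W_P)=\delta_X^2\,\chi([P]),$$
where $\chi$ is a character of $\mathrm{Gr}(\mathcal C)$. Choose an indecomposable $P$ for which the left side is non-zero. $\square$

## 4. Passing to the limit

In this section we show that the semisimple local systems $V_0(\Sigma)$ still carry an action of cobordisms.

### 4.1. A family of modular categories

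**Lemma 4.1.1.** *For all but finitely many $t$, the local systems $V_t(\Sigma)$ are the conformal blocks of a modular category $\mathcal C_t$. It has the same abelian category and tensor product functor as $\mathcal C$, and its twist is $\theta_se^{t^2N}$.*

*Proof.* A modular functor is a collection of local systems on moduli of curves, functorial in the labels, together with compatible isomorphisms describing their specializations and their pullbacks under forgetful maps [BK, Ch. 6]. All of these data are transported by $w(t)$. The moduli space of three-pointed spheres is a point, so the tensor product functor does not change. The associator and the braiding become Laurent polynomials in $t$.

Keep the evaluation and coevaluation morphisms of a projective generator. Their zigzag composites are invertible at $t=1$, hence for almost all $t$. Since the tensor product is exact, $\mathcal C_t$ is then rigid. It has the same transparent objects as $\mathcal C$, so it is modular.

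A modular functor is determined by its genus zero part [BW]. So $V_t$ is Lyubashenko's modular functor for $\mathcal C_t$. Its anomaly is a root of unity that depends continuously on $t$, hence is trivial. $\square$

**4.1.2.** From now on, surfaces are connected and have a projective label. We use the same letters $c_\gamma,a_\gamma$ for the $w(t)$-transforms of the handle maps of $\mathcal C$.

**Proposition 4.1.3.** *The maps $t^dc_\gamma$ and $t^da_\gamma$ are regular. They are the handle maps of $\mathcal C_t$, up to rescaling each space by a factor that depends only on the genus.*

*Proof.* We have $N(\gamma)^{d+1}=0$. So the grading in Proposition 2.2.2(b) lies in degrees $[-d,d]$. This gives regularity.

By 1.2.1, the handle maps of $\mathcal C_t$ are scalar multiples of $c_\gamma$ and $a_\gamma$. Let $\lambda_t$ be the product of the two scalars. We must show that $\lambda_t=t^{2d}$.

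By (1.2), the lens space function of $\mathcal C_t$ is $\lambda_tf_t$, where $f_t$ is the transform of $f$ under $w(t)$ at the cusp of $\mathcal M_{1,1}$. On the standard representation, $w(t)$ acts by conjugation and multiplies $\log T$ by $t^2$. So it multiplies $c$ by $t^{-2}$. Hence
$$f_t=t^{-2d}c^d\varphi_t .$$
By Proposition 2.2.2(b), $\varphi_t$ is polynomial in $t$, because $T$ has finite order on $M$. Also $\varphi_t(1)=\varphi(1)$.

A matrix coefficient is determined by its values on the set $c\neq0$. So Proposition 3.3.1 for $\mathcal C_t$ shows that $\varphi_t(S)\varphi_t(S^{-1})$ takes finitely many values. It is therefore a non-zero constant, and so is each factor. Thus $f_t(S)=t^{-2d}$. Handle cancellation says that $\lambda_tf_t(S)=1$. $\square$

**4.1.4.** Put $U(\Sigma)=V_0(\Sigma)$. From now on $c_\gamma,a_\gamma$ denote the normalized handle maps of $\mathcal C_t$, and also their limits on $U$. The limits satisfy the relations of 1.2.1. Every connected cobordism from $\Sigma$ to itself acts regularly, and so acts on $U(\Sigma)$.

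By Proposition 3.3.1, the numbers $\delta_X$ do not depend on $t$.

### 4.2. Cutting along simple projectives

**Lemma 4.2.1.** *There is a set $\mathcal X$ of simple projectives, containing $X$, such that $e=\sum_{Y\in\mathcal X}e_Y$ is a linear combination of elements $z_M$ for manifolds without links. The combination is the same for all $\mathcal C_t$.*

*Proof.* Some tensor power of $X$ has $X^*$ as a subquotient, and hence as a summand. So for some $k$, the sphere with $k$ holes labelled $X$ has non-zero conformal blocks.

Choose a mapping class $\phi$ that permutes the holes cyclically. Replacing it by a suitable power $\phi^{1+ik}$, we may assume that its trace is non-zero. Let $M$ be its mapping torus, with fiber slope $\infty$.

By Lemma 3.1.1, $z_M\in R$. So $z_M^2$ vanishes on the non-semisimple blocks. On a simple projective $Y$, the element $z_M$ acts by $\delta_Y^{-1}$ times the trace of $\phi$ with all labels equal to $Y$. This number is independent of $t$. Let $\mathcal X$ be the set on which it is non-zero. Then $e$ is a polynomial in $z_M^2$. $\square$

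**Lemma 4.2.2.** *Let a curve $\mu$ cut $\Sigma$ into $\Sigma_1$ and $\Sigma_2$. The decomposition of the image of $e(\mu)$ passes to the limit:*
$$e(\mu)\,U(\Sigma)=\bigoplus_{Y\in\mathcal X}U(\Sigma_1;Y^*)\otimes U(\Sigma_2;Y).$$

*Proof.* By Lemma 4.2.1, $e=e(\mu)$ is regular. So $\eta(t)^{-1}e\,\eta(t)$ has a limit $\bar e$, which commutes with $\eta$.

The image of $\bar e$ is a graded direct summand of $\psi U$ that is killed by $N$. Since the grading splits the monodromy filtration, this summand lies in degree $0$.

The idempotents $e$ and $\bar e$ are conjugate by an element $u$ for which $\eta^{-1}u^{\pm1}\eta$ is regular. Hence the inclusion of the image of $e$ and the projection onto it are both regular. $\square$

## Part III: Positivity

## 5. Handle maps are almost adjoint

In this section we compare the handle maps with an arbitrary harmonic metric on $U(F_n)$, for large $n$.

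### 5.1. A counting lemma

We call a sequence of numbers *small* if it is $O((D-\frac12)^n)$.

**Lemma 5.1.1.** *Let $I_n\subset A_n$ be vector spaces with $\dim A_n=O(D^n)$. Let $s_1,\dots,s_n$ be operators on $A_n$ that fix $I_n$ pointwise. Suppose that there are maps $c_k:A_{n-1}\to A_n$, $1\leq k\leq n$, such that*
$$s_ic_k=c_ks_i\ \text{ for } i<k,\qquad \ker\big((1-s_k)c_k\big)=I_{n-1}.$$
*Then the codimension of $I_n$ in the common fixed space of $s_1,\dots,s_n$ is small.*

*Proof.* Let $y_k(m)$ be the codimension of $I_{k+m}$ in the fixed space of $s_1,\dots,s_k$ on $A_{k+m}$.

The map $c_{k+1}$ sends this fixed space to the corresponding one in $A_{k+m+1}$. So $1-s_{k+1}$ has rank at least $y_k(m)$ on the latter. Hence
$$y_{k+1}(m)\leq y_k(m+1)-y_k(m).$$
Put $\Phi_k=\sum_m y_k(m)(D+\frac12)^{-m}$. Then $\Phi_0<\infty$ and $\Phi_{k+1}\leq(D-\frac12)\Phi_k$. Since $y_n(0)\leq\Phi_n$, we are done. $\square$

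**5.1.2.** Regard $F_{n+1}$ as an annulus with handles whose meridians are $\gamma,\alpha_1,\dots,\alpha_n$. Let $s_i$ be the mapping class that slides one foot of the handle $\gamma$ along the longitude of the $i$-th handle. Then $s_ic_\gamma=c_\gamma$ and $a_\gamma s_i=a_\gamma$.

**Lemma 5.1.3.** *In $U(F_{n+1})$, the image of $c_\gamma$ has small codimension in the space of vectors fixed by all the $s_i$. Dually, the functionals that factor through $a_\gamma$ have small codimension among the fixed functionals.*

*Proof.* We apply Lemma 5.1.1 with $I_n=\mathrm{im}\,c_\gamma$ and $c_k=c_{\alpha_k}$. Only the kernel condition needs proof.

Put $\alpha=\alpha_k$ and $\alpha'=s_k(\alpha)$. The curves $\alpha,\alpha',\gamma$ bound a pair of pants. If $s_kc_\alpha v=c_\alpha v$, then $c_\alpha v=c_{\alpha'}u$ for some $u$.

Choose a curve $\beta$ that meets each of $\alpha$ and $\gamma$ once and misses $\alpha'$. Then
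$$v=a_\beta c_\alpha v=c_{\alpha'}a_\beta u.$$
After surgery on $\alpha$, the curve $\alpha'$ is isotopic to $\gamma$. So $v\in\mathrm{im}\,c_\gamma$.

The dual statement is proved by transposing this argument. $\square$

### 5.2. Adjointness

**5.2.1.** Put $U'(\Sigma)=U(\Sigma)^\sigma$, and denote $\sigma$-transforms of maps by primes. The maps $c'_\gamma$ are injective and the maps $a'_\gamma$ are surjective.

An identity that involves only disjoint curves is an identity between morphisms of local systems on one stratum. So it persists for the primed maps. In particular, they are compatible with the decomposition of Lemma 4.2.2. We will *not* need $U'$ to be a topological field theory.

By (1.2), $a'_\gamma S^{-1}c'_\gamma$ is a scalar $\zeta$, independent of the surface.

**5.2.2.** For each $n$ choose a pairing $h:U(F_n)\times U'(F_n)\to\mathbb C$ as in Proposition 2.2.2(d). For an operator $x$ on $U(F_n)$, let $x^*$ be its adjoint on $U'(F_n)$. Write $x\approx y$ if the rank of $x-y$ is small. Put $\Lambda_\gamma=c_\gamma a_\gamma$.

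**Proposition 5.2.3.** *We have $\zeta\neq0$ and $\Lambda_\gamma^*\approx\zeta^{-1}\Lambda'_\gamma$ for every non-separating curve $\gamma$.*

*Proof.* All such curves are equivalent under the mapping class group. So we may take the one in 5.1.2.

The images of $\Lambda_\gamma^*$ and $c'_\gamma$ both lie in the space of vectors of $U'(F_n)$ fixed by the $s_i$. Both have dimension $\dim U(F_{n-1})$. By Lemma 5.1.3, both have small codimension in that space. The dual argument compares the kernels of $\Lambda_\gamma^*$ and $a'_\gamma$.

Hence $\Lambda_\gamma^*\approx c'_\gamma K a'_\gamma$ for an operator $K$ with small kernel.

Handle cancellation gives $\Lambda_\gamma S\Lambda_\gamma=\Lambda_\gamma$. Taking adjoints, we get $\zeta K^2\approx K$, and so $\zeta K\approx\mathrm{id}$. By (1.1), this forces $\zeta\neq0$. $\square$

We rescale the maps $c'_\gamma$ so that $\zeta=1$.

## 6. Reflection positivity

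In this section we prove the key case of Theorem B.

**Theorem 6.0.1.** *For $g\geq3$, the local system $V(F_g)$ is semisimple.*

### 6.1. The operator $\varepsilon$

**6.1.1.** Let $F$ have genus $g$, with one boundary circle labelled $X$ and a second boundary circle $\mu$. Let $G=F\cup_\mu\overline F$ be its double along $\mu$. Thus $G\simeq F_{2g}$.

Choose $2g$ disjoint arcs with ends on $\mu$ that cut $F$ into an annulus. Surgery on their doubles turns $G$ into the annulus $F_0$, whose space of conformal blocks is $\mathbb C$. Let $c_G$ and $a_G$ be the corresponding composites of handle maps. They are the maps of the cobordism $F\times I$. Put $v=c_G(1)$.

**6.1.2.** For $Y\in\mathcal X$, let $E_Y$ and $\overline E_Y$ be the conformal blocks of $F$ and $\overline F$, with $\mu$ labelled $Y^*$ and $Y$ respectively. Put $E=\bigoplus E_Y$. This notation applies both to $\mathcal C_t$ and to the limit.

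The vector
$$\beta=e(\mu)v\in\bigoplus_Y E_Y\otimes\overline E_Y$$
is a sum of non-zero multiples of the coevaluations given by $F\times I$. Likewise, $a_G$ restricts to a sum of multiples of the evaluations. Therefore
$$a_G(x\beta)=\mathrm{Tr}_\kappa(x):=\sum_Y\kappa_Y\,\mathrm{Tr}(x|E_Y),\qquad x\in\bigoplus_Y\mathrm{End}(E_Y). \tag{6.1}$$
Evaluating on $F\times S^1$ gives $\kappa_Y=\delta_Y/\delta_X$, which is independent of $t$. By Lemma 4.2.2, formula (6.1) also holds in the limit. So $\beta$ remains non-degenerate there.

**6.1.3.** Choose $x_0\in\mathcal M(F)$, and a tangential base point $y$ of $\mathcal M(G)$ lying over $(x_0,\bar x_0)$. Let $v'=c'_G(1)$. Define $\varepsilon_t\in\bigoplus\mathrm{End}(E_Y)$ by
$$j_y\big(e(\mu)v'\big)=\varepsilon_t\,\beta .$$
This family is regular. Let $\varepsilon$ be its limit.

**Lemma 6.1.4.** *For almost all $t\neq0$, the operator $\varepsilon_t$ is a map $E_X^{\sigma w(-1)}\to E_X^\sigma$ that is $\mathrm{Mod}(F)$-equivariant up to a character.*

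*Proof.* Any two systems of arcs as in 6.1.1 are connected by moves that replace one arc with an arc disjoint from the whole system [Ha].

Consider two systems related by one move. They give the same line $\mathbb Cv$, because they describe the same cobordism. This is an equality of local subsystems on the stratum where all the doubled arcs are pinched. So it persists after applying $\sigma$.

Hence the line $\mathbb Cv'$ does not depend on the arcs. It is therefore stable under the diagonal action of $\mathrm{Mod}(F)$.

Now $\mathcal M(\overline F)$ is the conjugate of $\mathcal M(F)$, and $\beta$ identifies $\overline E_X$ with the dual of $E_X$. By Proposition 2.2.2(c), it identifies the $\sigma$-transform of $\overline E_X$ with the dual of $E_X^{\sigma w(-1)}$. $\square$

**Proposition 6.1.5.** *The eigenvalues of $\varepsilon$ on $E_X$ lie on one open ray from the origin.*

**6.1.6. Proof of Theorem 6.0.1.** Take $t\neq0$ close to $0$. By the proposition, $\varepsilon_t$ is invertible on $E_X$, and the eigenvalues of $\mathrm{Ad}(\varepsilon_t)$ have positive real part.

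The boundary twists act on $E_X$ by scalars, so $\mathrm{End}(E_X^\sigma)$ descends to $\mathcal M_{g,2}$. It is semisimple by Lemmas 6.1.4 and 2.3.1. Hence so is $E_X^\sigma=V(F_g)^{\sigma w(t)}$, and therefore so is $V(F_g)$. $\square$

The rest of this section proves Proposition 6.1.5. We work in the limit theory.

### 6.2. Words

**6.2.1.** Let $\mathcal S\subset\mathrm{End}(E)$ be the algebra spanned by the connected cobordisms from $F$ to itself. We claim that $\varepsilon\in\mathcal S$.

By 2.2.3, $j_yv'$ is a linear combination of vectors $rv$ with $r\in\mathrm{Mod}(G)$. The manifold $F\times I$, with $G$ reparametrized by $r$, is a cobordism from $F$ to itself. If $p$ is its operator, then $e(\mu)rv=p\beta$. This proves the claim.

**6.2.2.** Attach a surface $B\simeq F_k$ to the circle of $F$ labelled $X$. Let $c_B$ and $a_B$ create and remove its $k$ handles, along one system of meridians.

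Let $\mathcal F$ be the free algebra on the set $\mathrm{Mod}(B\cup F)$. A generator $r$ acts by $a_B\,r\,c_B$ on $E$ and on $U(G)$. We write $p'$ for the action of $p\in\mathcal F$ by the primed maps. Let $\dagger$ be the antilinear anti-involution of $\mathcal F$ with $r^\dagger=r^{-1}$.

Take $k$ so large that $\mathcal F$ maps onto $\mathcal S$, and that some $\tilde e\in\mathcal F$ represents the combination of cobordisms $e(\mu)$ from Lemma 4.2.1. Put $\mathcal F_e=\tilde e^\dagger\mathcal F$. It is closed under products, and $p\mapsto p^\dagger$ maps it onto $\mathcal S$.

For $p\in\mathcal F_e$, define an operator on $E$ and a number by
$$p^\sharp=j_{x_0}\,p'\,j_{x_0}^{-1},\qquad q(p)=\mathrm{Tr}_\kappa(p^\dagger p^\sharp\varepsilon).$$
By 2.2.3, $p^\sharp\in\mathcal S$.

**Lemma 6.2.3.** *If $p^\dagger=0$ on $E$, then $p^\sharp\varepsilon=0$. For all other $p\in\mathcal F_e$, the numbers $q(p)$ lie on one open ray.*

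*Proof.* Form the chain $\Sigma=F_n\cup B\cup G$, with $n$ even and large. Let $\mathbf c=c_Bc_G:U(F_n)\to U(\Sigma)$, and let $\mathbf a$ be the map in the opposite direction. Consider the operators
$$\xi_p=\mathbf c\,a_G\,p^\dagger a_B\ \text{ on } U(\Sigma),\qquad \xi'_p=c'_B\,p'\,c'_G\,\mathbf a'\ \text{ on } U'(\Sigma).$$
For a word $p=r_1\cdots r_m$ we have
$$\xi_p=(\mathbf c\mathbf a)\,r_m^{-1}(c_Ba_B)\cdots r_1^{-1}(c_Ba_B),\qquad \xi'_p=(c'_Ba'_B)\,r_1\cdots(c'_Ba'_B)\,r_m\,(\mathbf c'\mathbf a').$$
Each bracket is a product of operators $\Lambda_\gamma$ or $\Lambda'_\gamma$. So Proposition 5.2.3 gives $\xi_p^*\approx\xi'_p$.

In terms of Lemma 4.2.2,
$$\xi'_pz=\mathbf a'z\otimes b'\otimes p'v',\qquad b'=c'_B(1)\neq0 .$$
The map $\mathbf a'$ is surjective, and $\dim U(F_n)$ is not small by (1.1). We draw two conclusions.

- Since $p^\dagger$ factors through $e(\mu)$, we have $\xi_pN(\mu)=0$. So $N(\mu)\xi'_p\approx0$, which forces $N(\mu)p'v'=0$.
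- If $p^\dagger=0$ on $E$, then $a_Gp^\dagger=0$ and $\xi_p=0$. This forces $p'v'=0$, and hence $p^\sharp\varepsilon=0$.

Now pinch $\mu$ and the two boundary circles of $B$. Let $N$ be the sum of the three logarithms. Let $j$ be the identification at a tangential base point that extends $y$.

The vector $u=\xi'_pz$ is killed by $N$. Suppose that $z$ lies in the subspace $Y_p=\ker(\xi_p^*-\xi'_p)$, which has small codimension. By Proposition 2.2.2(d),
$$0\leq h(ju,u)=h(\xi_p\,ju,\,z)=q(p)\cdot Q(z), \tag{6.2}$$
where
$$Q(z)=a_B(jb')\cdot h(\mathbf c\,j\,\mathbf a'z,\,z).$$
For the last equality in (6.2), note that $j$ respects the tensor decomposition, and that $e(\mu)$ commutes with $j$ and with $p'$. So the factor coming from $G$ is
$$a_G(p^\dagger j_y\,p'v')=a_G(p^\dagger p^\sharp\varepsilon\beta),$$
which equals $q(p)$ by (6.1). The function $Q$ does not depend on $p$.

Suppose that $p^\dagger\neq0$ on $E$. Then $\xi_p$ has rank $\dim U(F_n)$ on the subspace $U(F_n)\otimes U(B)\otimes e(\mu)U(G)$, which lies in $\ker N$.

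Equality in (6.2) implies that $u\in\mathrm{im}\,N$. In that case $z$ is orthogonal to $\xi_p(\ker N)$. So equality holds only inside a subspace of codimension $\dim U(F_n)$.

Given two such elements $p_1,p_2$, we can therefore choose $n$ and $z\in Y_{p_1}\cap Y_{p_2}$ so that both inequalities are strict. Then $q(p_1)/q(p_2)>0$. $\square$

### 6.3. Proof of Proposition 6.1.5

**6.3.1.** By Lemma 6.2.3, the assignment $p^\dagger\mapsto p^\sharp\varepsilon$ is a well-defined, injective, antilinear map from $\mathcal S$ to itself. It is therefore surjective. Hence $\varepsilon$ is invertible.

It follows that $p^\dagger\mapsto p^\sharp$ is an antilinear anti-automorphism of $\mathcal S$. We denote it by $x\mapsto x^\star$. After multiplying $\varepsilon$ by a scalar, we have
$$\mathrm{Tr}_\kappa(x\,x^\star\varepsilon)>0\quad\text{for all } 0\neq x\in\mathcal S. \tag{6.3}$$

The left side of (6.3) vanishes on the radical, so $\mathcal S$ is semisimple. For a minimal central idempotent $x$ we have $xx^\star\neq0$. So $\star$ preserves each simple factor.

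**6.3.2.** Consider a simple factor of $\mathcal S$ that acts non-trivially on $E_X$. We claim that $\mathrm{Tr}_\kappa$ is a positive multiple of the matrix trace on it.

Splice the manifold $\overline F\times S^1$ into $F\times I$ along the two curves parallel to $\partial F$. The resulting element of $\mathcal S$ acts on $E_Y$ by the scalar $\dim E_Y/(\delta_X\delta_Y)$. If our factor also acts non-trivially on $E_Y$, the scalars for $X$ and $Y$ agree. Hence $\kappa_Y=\dim E_Y/\dim E_X>0$, as claimed.

**6.3.3.** On this factor write $x^\star=J\,\bar x^{\mathsf T}J^{-1}$ with $J$ invertible. Substituting $x=u\bar z^{\mathsf T}$ in (6.3) gives
$$(\bar z^{\mathsf T}Jz)\cdot(\bar u^{\mathsf T}J^{-1}\varepsilon u)>0\quad\text{for all } u,z\neq0.$$
So, after rescaling $J$, both $J$ and $J^{-1}\varepsilon$ are positive definite. Their product $\varepsilon$ has positive eigenvalues. $\square$

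## 7. Proofs of the main theorems

### 7.1. Proof of Theorem B

**7.1.1.** Suppose that $\Sigma$ has a projective label and that $V(\Sigma)$ is semisimple. Pinch a non-separating curve $\gamma$. By exactness,
$$\mathrm{gr}_k\,\psi V(\Sigma)=V(\Sigma\setminus\gamma;\mathrm{gr}_k\mathsf A).$$
This is semisimple by Proposition 2.2.2(d). For every simple $L$, the object $L^*\boxtimes L$ is a subquotient of some $\mathrm{gr}_k\mathsf A$. So $V(\Sigma\setminus\gamma;L^*,L)$ is semisimple.

Start from Theorem 6.0.1 and iterate. We obtain semisimplicity for the labels $X,X^*,L_1,L_1^*,\dots,L_r,L_r^*$, in every genus $g\geq3$.

**7.1.2.** Let $\Sigma$ have labels $X,L_1,\dots,L_r$, with $V(\Sigma)\neq0$. Cut it off from one of the above surfaces of large genus along a curve $\mu$. Let $\Sigma'$ be the complement.

Then $V(\Sigma')\neq0$. Indeed, $\Sigma'$ is obtained from $\overline\Sigma$ by adding handles and a pair $X,X^*$, and these operations induce injections.

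The product $V(\Sigma)\boxtimes V(\Sigma')$ is a direct summand of $\psi V$ that is killed by $N$. So it embeds in $\mathrm{gr}_0\,\psi V$, which is semisimple. Hence $V(\Sigma)$ is semisimple. $\square$

### 7.2. Proof of Theorem A in the modular case

**7.2.1.** For an object $Q$, let $V(F_n;Q)$ be the conformal blocks of $F_n$ with one more boundary circle, labelled $Q$. Let $s_i$ slide this circle along the $i$-th handle.

**Lemma 7.2.2.** *The subspace $\mathrm{Hom}(\mathbf 1,Q)\otimes V(F_n)$ has small codimension in the space of vectors of $V(F_n;Q)$ fixed by all the $s_i$.*

*Proof.* We again use Lemma 5.1.1. If $s_kc_\alpha v=c_\alpha v$, then $c_\alpha v$ lies in the images of both $c_\alpha$ and $c_{\alpha'}$. Here $\alpha$, $\alpha'$ and the new circle bound a pair of pants.

The conformal blocks of the complement of these pants form an exact functor on $\mathcal C\boxtimes\mathcal C$. Its value on $(Q\boxtimes\mathbf 1)\otimes\mathsf A$ is $V(F_n;Q)$. The two images correspond to subobjects isomorphic to $Q\boxtimes\mathbf 1$ and $\mathbf 1\boxtimes Q$.

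The intersection of these subobjects is a sum of copies of $\mathbf 1\boxtimes\mathbf 1$. Hence $v\in\mathrm{Hom}(\mathbf 1,Q)\otimes V(F_{n-1})$. $\square$

**7.2.3.** Put $Y=\mathrm{gr}_k(L\otimes L')$. It suffices to show that every surjection $\pi:Y\to L''$ onto a simple object splits.

By Theorem B, $V(F_n;L,L',L''^*)$ is semisimple. Let the points labelled $L$ and $L'$ collide. Up to a scalar, the local monodromy is the double braiding. By exactness and Proposition 2.2.2(d), $V(F_n;Y,L''^*)$ is semisimple. So the surjection
$$V(F_n;Y,L''^*)\to V(F_n;L'',L''^*)$$
has an equivariant section.

The coevaluation embeds $V(F_n)$ in the target. Its image is fixed by the slides of a disc containing both circles. So the section carries it into the fixed space of Lemma 7.2.2, for $Q=Y\otimes L''^*$.

For large even $n$, by (1.1), the resulting subspace meets $\mathrm{Hom}(\mathbf 1,Q)\otimes V(F_n)$ non-trivially. Hence the map $\mathrm{Hom}(L'',Y)\to\mathrm{Hom}(L'',L'')$ is non-zero. Thus $\pi$ splits. $\square$

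### 7.3. The general case

**7.3.1. Proof of Theorem A.** A finite braided tensor category is a full braided subcategory of its center $\mathcal D$, closed under subquotients. The category $\mathcal D$ is unimodular.

Let $\widetilde{\mathcal D}$ be the ribbon extension of $\mathcal D$ [RT]. It is obtained by adjoining a square root of the canonical automorphism of the identity functor built from the two Drinfeld morphisms. As an abelian category it is $\mathcal D\oplus\mathcal D$. So it is unimodular, simple objects lift to it, and the braided forgetful functor preserves and reflects semisimplicity.

A unimodular ribbon category is spherical [SS], so its center is modular [Sh]. This center contains $\widetilde{\mathcal D}$ as a full braided subcategory closed under subquotients. The theorem now follows from Sect. 7.2. $\square$

**7.3.2. Proof of Corollary C.** If the double braiding is diagonalizable, the monodromy filtration is trivial, and Theorem A gives semisimplicity. For the converse we may pass to a ribbon category, as above. There the double braiding on $L\otimes L'$ is a multiple of the twist, which is diagonalizable on a semisimple object. This proves (a).

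For (b), let $L$ be simple. The projective object $X\otimes X^*\otimes L$ maps onto $L$, and it is a direct sum of objects $X\otimes L'$ with $L'$ simple. So every indecomposable projective is a summand of some $X\otimes L'$. Now apply Theorem A. $\square$

**Remark 7.3.3.** Theorem A also applies to finite-dimensional modules over the graded small quantum group of [GL, Part IX]. Reduce the grading modulo a sublattice of finite index on which the braiding is trivial in each variable. This gives an exact braided functor to a finite tensor category, and the functor preserves and reflects semisimplicity.
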